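\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Et}{\widetilde{\mathbb E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bk}{\mathbf k}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\avg}{\frac{1}{|\cF|}\sum_{\chi\in\cF}}

\title{Non-vanishing of central values of class group twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11F41, 11G40, 11M26}
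\keywords{central values, non-vanishing, class group characters, mollifier, toric periods}

\begin{document}

\begin{abstract}
Fix a holomorphic Hilbert newform with trivial central character. Assuming the Generalized Riemann Hypothesis (GRH), we prove that for every CM extension of large discriminant, a positive proportion of its twists by class group characters vanish at the central point to the least order that the root number allows. No average over the field is taken. For root number $+1$ we also obtain the lower bound in the Keating--Snaith conjecture up to a constant factor. We give applications to elliptic curves over Hilbert class fields and to supersingular reductions of CM elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

The order of vanishing of an $L$-function at the central point carries arithmetic information, and in a natural family it is expected to be almost always as small as the functional equation permits. A basic family arises from a fixed newform $f$ and an imaginary quadratic field $K$ of discriminant $-D$. It consists of the Rankin--Selberg $L$-functions $L(s,f\times\chi)$, where $\chi$ runs over the $h_K=D^{1/2+o(1)}$ characters of the class group. If $f$ belongs to an elliptic curve, their product is the $L$-function of that curve over the Hilbert class field of $K$.

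Michel and Venkatesh \cite{MV1} studied this family when the root number is $+1$. They showed that the number of non-zero central values is at least a small power of $D$, and on GRH their argument gives $\gg D^{1/2-\varepsilon}$. It is conjectured that a positive proportion are non-zero, and that the same holds over totally real fields (see the introduction of \cite{BT}). The two classical routes to such a result stop short even on GRH. The mollifier method calls for an asymptotic second moment, which is not available because the conductor is about the fourth power of the size of the family. The one-level density bounds the mean order of vanishing by $5/2$, whereas one needs a bound below $2$.

In this article we prove the conjecture for characters of finite order, over every totally real field, assuming GRH. We also show that a positive proportion of the central values follow the log-normal law predicted by Keating and Snaith \cite{KS}.

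\subsection{Main Results}
Let $F$ be a totally real field. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\A_F)$ which is in the discrete series at every infinite place. Fix a non-zero ideal $\mathfrak c\subset\cO_F$, and a finite set $S$ of finite places containing those that divide $\mathfrak c$ or the conductor of $\pi$. A finite place $v\notin S$ is called \emph{good}, and $q_v$ denotes its norm.

Let $K/F$ be a CM extension, $\eta$ its quadratic character and $D$ the norm of its relative discriminant. Put $\cO_{\mathfrak c}=\cO_F+\mathfrak c\cO_K$ and consider the finite group
\[
\mathcal C=\A_K^\times\big/K^\times\A_F^\times K_\infty^\times\widehat{\cO}_{\mathfrak c}^{\times}.
\]
We divide the characters of $\mathcal C$ into \emph{families}, placing two characters in the same family if they agree on the maximal compact subgroup of $K_v^\times/F_v^\times$ for every $v\in S$. The root number of $L(s,\pi\times\chi)=L(s,\pi_K\otimes\chi)$ is constant on each family $\cF$ (see Section \ref{sec:vector}), and we denote it by $\varepsilon(\cF)$. For example, if $F=\Q$, $\mathfrak c=(1)$ and no prime of $S$ divides $D$, then the class group characters of $K$ form a single family.

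\begin{theorem}\label{thm:main}
Assume GRH. There is a constant $c>0$, depending only on $F,\pi,\mathfrak c$ and $S$, such that the following holds for every $K$ with $D$ sufficiently large and every family $\cF$.
\begin{enumerate}
\item If $\varepsilon(\cF)=1$, then $L(\frac12,\pi\times\chi)\ne0$ for at least $c|\cF|$ characters $\chi\in\cF$.
\item If $\varepsilon(\cF)=-1$, then $L'(\frac12,\pi\times\chi)\ne0$ for at least $(\frac14-o(1))|\cF|$ characters $\chi\in\cF$.
\end{enumerate}
\end{theorem}

The substance of the theorem is the first part. The second is a standard application of the explicit formula, which we include for completeness. The constant $c$ is small and we have not computed it. We do not know how to remove GRH, or how to reach the expected proportion of $100\%$.

We detect non-vanishing with a weight. For good $v$ write
\[
\log L_v(s,\pi\times\chi)=\sum_{k\ge1}\frac{a(v,k)}{kq_v^{ks}},
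\]
where $a(v,k)$ depends on $\chi$. Let $\theta>0$ be a small constant and $x=D^\theta$. Put $\omega(t)=t^{-1/\log x}(1-\frac{\log t}{\log x})$ for $1\le t\le x$, and $\omega(t)=0$ for $t>x$. Define
\[
\cP_v=\sum_{k=1}^2\frac{a(v,k)\,\omega(q_v^k)}{kq_v^{k/2}},\qquad
\cP(\chi)=\sum_{\substack{v\text{ good}\\ q_v\le x}}\cP_v,\qquad
\cW(\chi)=L(\tfrac12,\pi\times\chi)e^{-\cP(\chi)}.
\]

\begin{proposition}\label{prop:weight}
Assume GRH. Suppose that $\varepsilon(\cF)=1$ and that $\theta$ is fixed and sufficiently small. Then for large $D$ we have $0\le\cW(\chi)\ll_\theta1$ for every $\chi\in\cF$, and
\[
\sum_{\chi\in\cF}\cW(\chi)\gg|\cF|.
\]
\end{proposition}

Our second theorem describes the size of the central values. Let $\pi_1=\pi,\pi_2,\dots,\pi_r$ be pairwise non-isomorphic representations as above, unramified at the good places. With the convention $\log0=-\infty$, set
\[
\cL_i(\chi)=\frac{\log L(\frac12,\pi_i\times\chi)+\frac12\log\log D}{\sqrt{\log\log D}}.
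\]
Let $\gamma$ be the standard Gaussian measure on $\mathbb R^r$. The sign $\varepsilon(\cF)$ always refers to $\pi_1$.

\begin{theorem}\label{thm:clt}
Assume GRH. There is a constant $c>0$, depending only on $F,\mathfrak c,S$ and the $\pi_i$, such that for all fixed real $a<b_1$ and $b_2,\dots,b_r$,
\begin{multline*}
\frac1{|\cF|}\#\big\{\chi\in\cF:\ a<\cL_1(\chi)<b_1,\ \ \cL_i(\chi)<b_i\ \text{ for }2\le i\le r\big\}\\
\ge c\,\gamma\Big((a,b_1)\times\prod_{i=2}^r(-\infty,b_i)\Big)-o(1)
\end{multline*}
as $D\to\infty$, uniformly over families with $\varepsilon(\cF)=1$.
\end{theorem}

For $r=1$, the Keating--Snaith conjecture asserts equality with $c=1$. Throughout, GRH is assumed for $L(s,\pi_i\times\chi)$ with $\chi\in\cF$, and for $\zeta_F(s)$, $L(s,\eta)$, $L(s,\pi_i\times\pi_j)$ and $L(s,\pi_i\times\pi_j\otimes\eta)$.

\subsection{Applications}
In this subsection $K$ is imaginary quadratic of discriminant $-D$, and $H_K$ is its Hilbert class field.

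\begin{corollary}\label{cor:rank}
Assume GRH. Let $E/\Q$ be an elliptic curve of conductor $N$ without complex multiplication, and let $D\to\infty$ with $(D,N)=1$.
\begin{enumerate}
\item If $(\frac{-D}{N})=-1$, then $\gg_E h_K$ characters of $\operatorname{Gal}(H_K/K)$ do not occur in $E(H_K)\otimes\mathbb C$.
\item If every prime dividing $N$ splits in $K$, then the conjugates of a Heegner point generate a subgroup of $E(H_K)$ of rank at least $(\frac14-o(1))h_K$.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:clt} produces many characters for which one central value is far larger than several others. This allows us to treat test functions which are not Hecke eigenfunctions.

\begin{corollary}\label{cor:ss}
Assume GRH. Let $\ell$ be a prime and $\Phi$ a non-constant complex function on the supersingular $j$-invariants in characteristic $\ell$. Suppose that $\ell$ is inert in $K$. Let $j\in H_K$ be the invariant of a curve with complex multiplication by $\cO_K$, and let $\mathfrak l$ be a prime of $H_K$ above $\ell$. Then for large $D$ the matrix
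\[
\big(\Phi(j^{\sigma\tau}\bmod\mathfrak l)\big)_{\sigma,\tau\in\operatorname{Gal}(H_K/K)}
\]
has rank $\gg_{\ell,\Phi}h_K$.
\end{corollary}

\subsection{Discussion of past work}
For a fixed field $K$ and characters of $p$-power conductor, generic non-vanishing is due to Vatsal \cite{Vat} and Cornut \cite{Cor}. When $K$ varies, Michel and Venkatesh \cite{MV1} evaluated the first moment by equidistribution and divided by a bound for the individual values. Templier \cite{Tem} obtained a power of $D$ for the central derivatives. Burungale and Tian \cite{BT} showed by a geometric argument that the number of non-vanishing twists tends to infinity over totally real fields, and Wen \cite{Wen} has recently obtained power bounds for orthogonal groups of higher rank. For the class group $L$-functions themselves, which have degree two, see Fouvry and Iwaniec \cite{FI} and Blomer \cite{Blo}.

Blomer and Brumley \cite{BB} bounded fractional moments in the present family on GRH. Blomer, Brumley and Radziwi\l\l\ \cite{BBR} evaluated twisted mean squares of toric periods over $\Q$ and combined them with mollifiers to prove upper bounds; see also \cite{AB}. Proposition \ref{prop:first} below is a version of their formula over $F$. We prove it by the spectral method of \cite{CU,Ven}.

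The principle that on GRH a twisted first moment suffices for positive-proportion non-vanishing appears in the work of Lester and Radziwi\l\l\ \cite{LR}, which builds on \cite{Sou,Har,RS1}. Bui, Evans, Lester and Pratt \cite{BELP} used a mollified central value as a weight to extract Gaussian statistics, and deduced non-vanishing of linear combinations by making one value dominate. We use these ideas for Theorem \ref{thm:clt} and Corollary \ref{cor:ss}. Both \cite{LR} and \cite{BELP} estimate higher mollified moments. We replace that step by a pointwise minorant modelled on the Brun--Hooley sieve \cite{FH}. Radziwi\l\l\ and Soundararajan \cite{RS2} obtain lower bounds in the Keating--Snaith conjecture whenever the one-level density gives non-vanishing, which it does not do here when $\varepsilon(\cF)=1$.

\subsection{Outline of the proof}
On GRH, the sum $\cP(\chi)$ is an upper bound for $\log L(\frac12,\pi\times\chi)$ up to an additive constant. Hence $\cW$ is bounded, and it is enough to show that its mean is bounded away from zero.

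We can average the central value only against short Dirichlet polynomials, and $e^{-\cP}$ is not one. However, the central values are non-negative, so it suffices to find a short Dirichlet polynomial $\cM$ with $\cM\le2e^{-\cP}$ everywhere. We cut $\cP$ into blocks, truncate the exponential series in each block, and multiply by a factor which turns negative as soon as any block is too large for its truncation to be accurate.

In place of the central values we average the squares of toric periods, which Waldspurger's formula bounds from above by the central values. The equidistribution of torus orbits turns their average against $\cM$ into an expectation over independent random variables. This expectation is of size $L(1,\eta)^{-1}$, exactly the factor that separates the periods from the central values. The argument therefore loses only a constant, however the small primes behave in $K$.

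\subsection{Organization of the paper}
Section \ref{sec:model} sets up the random model, and Section \ref{sec:random} constructs the mollifier and evaluates it there. The results for root number $+1$ are proved in Section \ref{sec:proofs}, and those for root number $-1$ in Section \ref{sec:odd}. The twisted first moment is established in Section \ref{sec:first}.

\section{Class group twists -- Reduction to a random model}\label{sec:model}

From now on $D$ is large. Implied constants may depend on $F,\mathfrak c,S$ and the $\pi_i$. Until Section \ref{sec:first}, sums and products over $v$ run over good places. All $L$-functions are written without their archimedean factors.

Let $\alpha_v^{\pm1}$ be the Satake parameters of $\pi$ and $\lambda_v=\alpha_v+\alpha_v^{-1}$, and define $\lambda_{i,v}$ likewise for $\pi_i$. These representations are tempered at every place \cite{Bla}, so $|\alpha_v|=1$. We put $\eta_v=1,-1,0$ according as $v$ is split, inert or ramified in $K$. Since $D$ is large, $\eta$ is ramified at some good place. Thus $\pi_i\not\cong\pi_j\otimes\eta$ for all $i,j$, and the functions $L(s,\pi_i\times\chi)$ and $L(s,\pi_i\times\pi_j\otimes\eta)$ are entire. The conductor of $L(s,\pi_i\times\chi)$ is $\asymp D^2$, and its gamma factor does not depend on $K$ or $\chi$.

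\subsection{The random model}
For each split or ramified $v$ choose a prime $\mathfrak P_v$ of $K$ above $v$, and put $X_v=\chi(\mathfrak P_v)$. As $\chi$ is trivial on $\A_F^\times$, we have $X_v=\pm1$ for ramified $v$, and
\begin{equation}\label{eq:coeff}
a(v,k)=(\alpha_v^k+\alpha_v^{-k})\times
\begin{cases}
X_v^k+X_v^{-k}&\text{if $v$ is split},\\
X_v^k&\text{if $v$ is ramified},\\
1+(-1)^k&\text{if $v$ is inert}.
\end{cases}
\end{equation}
In the random model the $X_v$ are independent, uniform on the unit circle for split $v$ and on $\{\pm1\}$ for ramified $v$. We write $\E$ for the expectation. Through \eqref{eq:coeff}, we regard $\cP_v$, $\cP$ and $L_v(\frac12)=L_v(\frac12,\pi\times\chi)$ both as functions of $\chi$ and as random variables.

By a \emph{polynomial} we mean a finite sum $A=\sum_{\bk}c_{\bk}X^{\bk}$, where $X^{\bk}=\prod_vX_v^{k_v}$, with $k_v\in\mathbb Z$ for split $v$ and $k_v\in\{0,1\}$ for ramified $v$. Put $N(\bk)=\prod_vq_v^{|k_v|}$. The \emph{length} of $A$ is the largest $N(\bk)$ with $c_{\bk}\neq0$.

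\begin{lemma}\label{lem:orth}
There is a constant $c_0>0$ such that every polynomial $A$ of length at most $c_0D$ satisfies
\[
\avg A(\chi)=\E(A).
\]
\end{lemma}

\begin{proof}
Let $\bk\ne0$. Then $X^{\bk}=\chi(\mathfrak A)$ for the integral ideal
\[
\mathfrak A=\prod_{k_v>0}\mathfrak P_v^{k_v}\prod_{k_v<0}\overline{\mathfrak P}_v^{\,|k_v|},
\]
which has norm $N(\bk)$. The sum of $\chi(\mathfrak A)$ over $\cF$ vanishes unless the class of $\mathfrak A$ in $\mathcal C$ lies in the subgroup generated by the maximal compact subgroups of $K_v^\times/F_v^\times$, $v\in S$. In that case $\mathfrak A\mathfrak R=\xi\mathfrak b\cO_K$, where $\mathfrak R$ is a product of distinct ramified primes above $S$, $\xi\in K^\times$, and $\mathfrak b$ is a fractional ideal of $F$.

The ideal $\mathfrak A\mathfrak R$ does not come from $F$, so $\xi\ne\bar\xi$. Since $\xi\mathfrak b\subset\cO_K$, the set $(\xi-\bar\xi)\mathfrak b$ lies in the different of $K/F$. Taking norms gives
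\[
D\le N_{K/\Q}(\xi-\bar\xi)\,(N\mathfrak b)^2\le4^{[F:\Q]}N(\mathfrak A\mathfrak R)\ll N(\bk).\qedhere
\]
\end{proof}

We next state the twisted first moment, whose proof is deferred to Section \ref{sec:first}. Put
\begin{equation}\label{eq:kappa}
\kappa_v=\frac{\zeta_v(2)}{L_v(1,\eta)L_v(1,\pi,\ad)},\qquad \rho_v=\kappa_vL_v(\tfrac12).
\end{equation}

\begin{proposition}\label{prop:first}
There are constants $\delta,A_0>0$ with the following property. If $\varepsilon(\cF)=1$, then there are numbers $w(\chi)$, $\chi\in\cF$, such that
\begin{equation}\label{eq:wL}
0\le w(\chi)\ll\frac{|L(\frac12,\pi\times\chi)|}{L(1,\eta)},
\end{equation}
and such that every polynomial $A$ in the variables $X_v$ with $q_v\le x$ satisfies
\begin{equation}\label{eq:first}
\avg w(\chi)A(\chi)=\E\Big(A\prod_{q_v\le x}\rho_v\Big)+O\big(\|A\|D^{-\delta}\big).
\end{equation}
Here $\|A\|=\sum_{\bk}|c_{\bk}|N(\bk)^{A_0}$.
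\end{proposition}

Note that this norm is submultiplicative: $\|AA'\|\le\|A\|\,\|A'\|$.

\subsection{Sums over primes}

\begin{lemma}\label{lem:primes}
Assume GRH and let $z\ge3$.
\begin{enumerate}
\item Let $(b_v,e)$ be either $(1,1)$ or $(\lambda_{i,v}\lambda_{j,v},\mathbf 1_{i=j})$. Then
\[
\sum_{q_v\le z}\frac{b_v\log q_v}{q_v}=e\log z+O(1),\qquad
\sum_{q_v\le z}\frac{b_v}{q_v}=e\log\log z+O(1).
\]
\item Let $b_v$ be $\eta_v$, $\eta_v\lambda_{i,v}\lambda_{j,v}$ or $1-\eta_v^2$. Then
\[
\sum_{q_v\le z}\frac{b_v\log q_v}{q_v}\ll\log\log D,\qquad
\sum_{q_v\le z}\frac{b_v}{q_v}\ll\log\log\log D.
\]
\item If $z\ge(\log D)^6$, then $\prod_{q_v\le z}\kappa_v\asymp L(1,\eta)^{-1}$. Moreover $L(1,\eta)=D^{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by partial summation from the prime number theorem on GRH \cite[Theorem 5.15]{IK}. For the first two choices in (2), the same theorem gives $\sum_{q_v\le t}b_v\log q_v\ll t^{1/2}\log^2(Dt)$. This bound also holds for the third choice, because the sum of $\log q_v$ over the ramified places is at most $\log D$. Hence the places with $q_v>(\log D)^6$ contribute $O(1)$ to both sums in (2), and we bound the remaining terms trivially.

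The same estimate shows that $\log L(1,\eta)=\sum_{q_v\le z}\eta_v/q_v+O(1)$ for $z\ge(\log D)^6$. Since $\log\kappa_v=-(\eta_v+\lambda_v^2-1)/q_v+O(q_v^{-2})$, part (3) follows from (1) and (2).
\end{proof}

\section{A random computation}\label{sec:random}

In this section we assume GRH. We take $D$ large in terms of $\theta$, and then the implied constants do not depend on $\theta$. For $j\ge1$ put
\[
x_j=x^{e^{1-j}},\qquad P_j=\sum_{x_{j+1}<q_v\le x_j}\cP_v.
\]
Thus $\cP=\sum_jP_j$, and $P_j=0$ once $x_j<2$. Let $J=\lfloor\log\log\log D\rfloor$ and $y=x_{J+1}$, so that $y=D^{o(1)}$ and $\log\log y=\log\log D+O(J)$. Define $\cT=(\cT_1,\dots,\cT_r)$ by
\[
\cT_i=\frac1{\sqrt{\log\log D}}\sum_{\substack{v\text{ split}\\ q_v\le y}}\frac{\lambda_{i,v}(X_v+X_v^{-1})}{\sqrt{q_v}}.
\]

\subsection{A change of measure}
Put
\[
Z=\E\Big(e^{-\cP}\prod_{q_v\le x}\rho_v\Big),\qquad
\Et(Y)=\frac1Z\,\E\Big(Ye^{-\cP}\prod_{q_v\le x}\rho_v\Big).
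\]
Under the probability measure $\Et$ the $X_v$ are still independent. For $q_v\le x$ the variable $X_v$ has density $e^{r_v}/\E(e^{r_v})$, where $r_v=\log L_v(\frac12)-\cP_v$.

\begin{lemma}\label{lem:tilt}
The following statements hold.
\begin{enumerate}
\item We have $Z\asymp L(1,\eta)^{-1}$.
\item We have $\Et(e^{8|P_j|})\ll1$ uniformly in $j$.
\item Under both $\E$ and $\Et$, every mixed moment of $\cT$ tends to the corresponding moment of $\gamma$ as $D\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $q_v\le x$ let
\[
\epsilon_v=\frac{\log q_v}{q_v\log x}+\frac1{q_v^{3/2}},
\qquad\text{so that}\qquad \epsilon_v\le\frac2{q_v},\quad\sum_{q_v\le x}\epsilon_v\ll1.
\]
We have $0\le1-\omega(t)\le2\log t/\log x$ for all $t\ge1$. By \eqref{eq:coeff} we also have $|a(v,k)|\le4$ and $\E(a(v,1))=0$. Therefore $r_v\ll q_v^{1/2}\epsilon_v$ and $\E(r_v)\ll\epsilon_v$. In particular $r_v^2\ll\epsilon_v$, and so $\E(e^{r_v})=\exp(O(\epsilon_v))$. Since $Z=\prod_{q_v\le x}\kappa_v\E(e^{r_v})$, part (1) follows from Lemma \ref{lem:primes}(3).

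The density of $X_v$ is $1+O(q_v^{1/2}\epsilon_v)$. Hence
\begin{equation}\label{eq:compare}
\Et(f)=\E(f)+O(\epsilon_v)\qquad\text{whenever }f=f(X_v)\ll q_v^{-1/2}.
\end{equation}
Now $\cP_v\ll q_v^{-1/2}$ and $\E(\cP_v)\ll1/q_v$, so $\Et(e^{\pm8\cP_v})=1+O(1/q_v)$. The sum of $1/q_v$ over $x_{j+1}<q_v\le x_j$ is bounded, and (2) follows by independence.

For (3), fix $u\in\mathbb R^r$ and put $f_v=q_v^{-1/2}(X_v+X_v^{-1})\sum_iu_i\lambda_{i,v}$ for split $v$ with $q_v\le y$. Under either measure, \eqref{eq:compare} shows that the absolute values of the means of the $f_v$ have sum $O_u(1)$. By \eqref{eq:compare} and Lemma \ref{lem:primes}, their second moments have sum
\[
\sum_{q_v\le y}\frac{1+\eta_v}{q_v}\Big(\sum_iu_i\lambda_{i,v}\Big)^2+O_u(J)=|u|^2\log\log D+O_u(J).
\]
Expanding each factor $\exp(f_v/\sqrt{\log\log D})$ to second order, we find that the mean of $e^{u\cdot\cT}$ tends to $e^{|u|^2/2}$. As this holds for every $u$, the moments converge.
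\end{proof}

\subsection{The mollifier}
For even $\ell$, the polynomial $E_\ell(t)=\sum_{k\le\ell}t^k/k!$ is positive on $\mathbb R$ \cite[Lemma 1]{RS1}. By Taylor's theorem, for all real $t$,
\begin{equation}\label{eq:taylor}
|e^tE_\ell(-t)-1|\le e^{2|t|}\frac{|t|^{\ell+1}}{(\ell+1)!}\le2^{-\ell}e^{4|t|}.
\end{equation}
Let $m$ be a positive integer and $\ell_j=8mj$. Our mollifier is the polynomial
\[
\cM=(1-\Delta)\prod_{j\ge1}E_{\ell_j}(-P_j),\qquad\text{where}\quad
\Delta=\sum_{j\ge1}\Big(\frac{P_j}{mj}\Big)^2.
\]
We also put $R_j=e^{P_j}E_{\ell_j}(-P_j)>0$, so that $\cM=e^{-\cP}(1-\Delta)\prod_jR_j$.

\begin{lemma}\label{lem:mollifier}
For all values of the $X_v$ we have $\cM\le2e^{-\cP}$. Moreover $\|\cM\|\le x^{Cm}$, where $C$ does not depend on $m$ or $\theta$.
\end{lemma}

\begin{proof}
If $\Delta\ge1$ then $\cM\le0$. Otherwise $|P_j|\le\ell_j/8$ for every $j$. Then \eqref{eq:taylor} gives $R_j\le1+(e^4/2^8)^{mj}\le1+4^{-j}$, so $\prod_jR_j\le e^{1/3}<2$.

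We have $\|P_j\|\ll x_j^{2A_0+1}$, and $P_j=0$ unless $x_j\ge2$. Hence $1+\|P_j\|\le x_j^{C'}$ for a constant $C'$. It follows that $\|E_{\ell_j}(-P_j)\|\le x_j^{C'\ell_j}$ and $\|1-\Delta\|\le3x^{2C'}$. The second claim follows because $\sum_j\ell_je^{1-j}\ll m$.
\end{proof}

\begin{proposition}\label{prop:random}
There is a choice of $m$, independent of $\theta$, such that for every fixed $Q\in\mathbb R[t_1,\dots,t_r]$,
\[
\E\Big(\cM\,Q(\cT)^2\prod_{q_v\le x}\rho_v\Big)\ge Z\Big(\frac12\int Q^2\,d\gamma-o(1)\Big).
\]
\end{proposition}

\begin{proof}
Let $R'$ and $\Delta'$ be the parts of $\prod_jR_j$ and $\Delta$ with $j\le J$, and let $R''$ and $\Delta''$ be the parts with $j>J$. Write $Y=Q(\cT)^2$. The pair $(R',\Delta')$ involves only places with $q_v>y$, while $(R'',\Delta'',Y)$ involves only places with $q_v\le y$. By independence, the left-hand side divided by $Z$ equals
\begin{equation}\label{eq:split}
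\Et\big(R'(1-\Delta')\big)\,\Et(R''Y)-\Et(R')\,\Et(R''\Delta''Y).
\end{equation}

Let $\|\cdot\|_p$ denote the $L^p$-norm for $\Et$. By \eqref{eq:taylor} and Lemma \ref{lem:tilt}(2), both $\Et(R_j)$ and $\Et(R_j^2)$ are $1+O(2^{-\ell_j})$. Expanding the square and using independence, we obtain
\[
\|R'-1\|_2^2\ll2^{-8m},\qquad\|R''-1\|_2^2\ll2^{-8J}.
\]
Lemma \ref{lem:tilt}(2) also gives $\|P_j^2\|_4\ll1$, so that
\[
\|\Delta'\|_4\ll m^{-2},\qquad\|\Delta''\|_4\ll J^{-1}.
\]
Consequently $\Et(R'(1-\Delta'))=1+O(m^{-2})$, and we fix $m$ so that this is at least $\frac12$.

By Lemma \ref{lem:tilt}(3) we have $\Et(Y)\to\int Q^2\,d\gamma$ and $\|Y\|_4\ll_Q1$. Since $J\to\infty$, H\"older's inequality gives
\[
\Et(R''Y)=\int Q^2\,d\gamma+o(1),\qquad
0\le\Et(R''\Delta''Y)\le\|R''\|_2\|\Delta''\|_4\|Y\|_4=o(1).
\]
Inserting these estimates in \eqref{eq:split} proves the proposition.
\end{proof}

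\section{Proofs of the results for root number $+1$}\label{sec:proofs}

Fix $m$ as in Proposition \ref{prop:random}, and then fix $0<\theta\le\min(\frac15,\frac{\delta}{2Cm})$.

\begin{proof}[Proof of Proposition \ref{prop:weight} and Theorem \ref{thm:main}(1)]
We use the inequality of Soundararajan \cite{Sou} in the form given by Chandee \cite[Theorem 2.1]{Cha}. Let $L(s)$ be an entire $L$-function of bounded degree and analytic conductor $\mathfrak q$ which satisfies the Ramanujan bound and GRH, and write $\log L(s)=\sum_nb(n)n^{-s}$. Then for large $x$,
\[
\log|L(\tfrac12)|\le\operatorname{Re}\sum_{n\le x}\frac{b(n)\omega(n)}{\sqrt n}+O\Big(1+\frac{\log\mathfrak q}{\log x}\Big).
\]
For $L(s,\pi_i\times\chi)$, the places in $S$ and the terms with $k\ge3$ contribute $O(1)$ to the sum. This $L$-function is real on the real axis, so GRH implies that its central value is non-negative. Writing $\cP^{(i)}$ for the sum $\cP$ formed with $\pi_i$, we obtain
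\begin{equation}\label{eq:majorant}
\log L(\tfrac12,\pi_i\times\chi)\le\cP^{(i)}(\chi)+O(1/\theta).
\end{equation}
In particular $0\le\cW\le C_1$ for a constant $C_1$.

Let $Q$ be a fixed real polynomial in $r$ variables. By \eqref{eq:wL} and Lemma \ref{lem:tilt}(1) there is a constant $c_1>0$ with $\cW\ge4c_1Z^{-1}we^{-\cP}$. Since $w\ge0$, Lemma \ref{lem:mollifier} gives
\[
\cW\,Q(\cT)^2\ge2c_1Z^{-1}\,w\,\cM\,Q(\cT)^2
\]
at every $\chi\in\cF$. We average over $\cF$ and apply \eqref{eq:first}. The error term is $o(1)$, because $Z=D^{o(1)}$ and
\[
\|\cM\,Q(\cT)^2\|\ll_Q x^{Cm}y^{O_Q(1)}\le D^{\delta/2+o(1)}.
\]
Proposition \ref{prop:random} now yields
\begin{equation}\label{eq:key}
\avg\cW(\chi)\,Q(\cT(\chi))^2\ge c_1\int Q^2\,d\gamma-o(1).
\end{equation}
Taking $Q=1$ proves the proposition. Since $\cW\le C_1$, it also shows that $\cW(\chi)\ne0$ for at least $(c_1/C_1-o(1))|\cF|$ characters.
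\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
By Lemmas \ref{lem:orth} and \ref{lem:tilt}(3), the distribution of $\cT(\chi)$ over $\cF$ converges to $\gamma$, together with all its moments. Consider the weighted distribution
\[
\mu_{\cF}(\Omega)=\avg\cW(\chi)\mathbf 1_\Omega(\cT(\chi)),\qquad\Omega\subset\mathbb R^r.
\]
It is at most $C_1$ times the unweighted one. Hence any sequence of families with $D\to\infty$ has a subsequence along which $\mu_\cF$ converges, with all its moments, to a measure $f\,d\gamma$ with $0\le f\le C_1$. By \eqref{eq:key},
\[
\int Q^2(f-c_1)\,d\gamma\ge0
\]
for every real polynomial $Q$. Polynomials are dense in $L^2(\gamma)$ and $f$ is bounded, so $f\ge c_1$ almost everywhere.

It follows that $\mu_\cF(\Omega)\ge c_1\gamma(\Omega)-o(1)$ for every fixed compact box $\Omega$. The characters with $\cW<c_1/2$ contribute at most $\frac12c_1\gamma(\Omega)+o(1)$ to $\mu_\cF(\Omega)$. Therefore
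\begin{equation}\label{eq:box}
\frac1{|\cF|}\#\big\{\chi\in\cF:\ \cT(\chi)\in\Omega,\ \cW(\chi)\ge c_1/2\big\}\ge\frac{c_1}{2C_1}\gamma(\Omega)-o(1).
\end{equation}

It remains to pass from $\cT_i$ to $\cL_i$. Put $Y_i=\cP^{(i)}-\sqrt{\log\log D}\,\cT_i$. In the random model, \eqref{eq:coeff} and Lemma \ref{lem:primes} give
\[
\E(Y_i)=\frac12\sum_{q_v\le x}\frac{(1-\eta_v)(\lambda_{i,v}^2-2)}{q_v}+O(J)=-\frac12\log\log D+O(J).
\]
The variance of $Y_i$ is $O(J)$. Indeed, the split places with $q_v\le y$ contribute $O(1)$, the places with $y<q_v\le x$ and the ramified places contribute $O(J)$, and the inert places contribute nothing. As $Y_i^2$ has length at most $x^4\le c_0D$, Lemma \ref{lem:orth} shows that
\[
\avg\big(Y_i(\chi)+\tfrac12\log\log D\big)^2\ll J^2.
\]

Thus $|Y_i+\frac12\log\log D|\le J^2$ for all $i$, outside a set of $o(|\cF|)$ characters. For the remaining characters counted in \eqref{eq:box} we have $\log\cW=O(1)$, and so $\cL_1=\cT_1+o(1)$. By \eqref{eq:majorant} they also satisfy $\cL_i\le\cT_i+o(1)$ for every $i$. We conclude by letting $\Omega$ exhaust the open box in the theorem.
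\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}(1)]
The class group characters form one family, with root number $-(\frac{-D}N)=1$. Nekov\'a\v r \cite{Nek} proved that if $E$ has no complex multiplication and the central value of its twist by $\chi$ is non-zero, then the corresponding isotypic component of $E(H_K)\otimes\mathbb C$ vanishes. The claim follows from Theorem \ref{thm:main}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Write $\Phi=a_0+\sum_{i=1}^ra_i\phi_i$, where $r\ge1$, the numbers $a_1,\dots,a_r$ are non-zero, and the $\phi_i$ are Hecke eigenfunctions belonging to distinct newforms $\pi_i$ of weight $2$ and level $\ell$. The root number is $+1$ because $\ell$ is inert. Gross's formula (\cite[Proposition 11.2]{Gro}, and \cite{CST} for general $D$) states that for $D>4$,
\[
\Big|\sum_\sigma\chi(\sigma)\phi_i(j^\sigma\bmod\mathfrak l)\Big|^2=c(\phi_i)\sqrt D\,L(\tfrac12,\pi_i\times\chi),
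\]
with $c(\phi_i)>0$ depending only on $\phi_i$.

By Theorem \ref{thm:clt}, there are $\gg h_K$ non-trivial characters with $\cL_1(\chi)>1$ and $\cL_i(\chi)<0$ for $i\ge2$. For these, the term $i=1$ dominates in $\sum_\sigma\chi(\sigma)\Phi(j^\sigma\bmod\mathfrak l)$, so this Fourier coefficient is non-zero. The rank of the matrix equals the number of non-zero Fourier coefficients.
\end{proof}

\section{Proofs of the results for root number $-1$}\label{sec:odd}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $U=\log(c_0D)$, and write the zeros of $L(s,\pi\times\chi)$ as $\frac12+it$ with $t$ real. Since the conductor is $\asymp D^2$, the explicit formula with the Fej\'er kernel (see \cite{Mes}) gives
\[
\sum_t\Big(\frac{\sin(tU/2)}{tU/2}\Big)^2
=2-\frac2U\sum_{q_v^k\le e^U}\frac{a(v,k)\log q_v}{q_v^{k/2}}\Big(1-\frac{k\log q_v}U\Big)+O\Big(\frac1U\Big).
\]
The left-hand side is at least the order of vanishing at $\frac12$.

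We average over $\cF$. By Lemma \ref{lem:orth}, this replaces $a(v,k)$ by $\E(a(v,k))$. The terms with $k=1$ then vanish, and those with $k\ge3$ contribute $O(1)$ to the sum. For unramified $v$ we have $\E(a(v,2))=(1-\eta_v)(\lambda_v^2-2)$. By Lemma \ref{lem:primes} and partial summation, the terms with $k=2$ contribute
\[
-\int_0^{U/2}\Big(1-\frac{2u}U\Big)du+O(\log\log D)=-\frac U4+O(\log\log D).
\]
Hence the mean order of vanishing is at most $\frac52+o(1)$. If $\varepsilon(\cF)=-1$, every order is odd. The proportion $p$ of simple zeros then satisfies $p+3(1-p)\le\frac52+o(1)$, so $p\ge\frac14-o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}(2)]
The rank in question is the number of characters $\chi$ for which the $\chi$-component of the Heegner point is non-zero in $E(H_K)\otimes\mathbb C$. By the Gross--Zagier formula \cite{GZ,CST}, this happens exactly when the central derivative is non-zero. Now apply Theorem \ref{thm:main}(2).
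\end{proof}

\section{The twisted first moment}\label{sec:first}

In this section we prove Proposition \ref{prop:first}, without using GRH. Let $T$ be the torus over $F$ with $T(F)=K^\times/F^\times$. Put $T_v=T(F_v)$, and let $T_v^c$ be its maximal compact subgroup. We write $[T]=T(F)\backslash T(\A_F)$, and similarly for other groups. Integrals over these quotients are taken with respect to the invariant probability measure.

\subsection{The test vector}\label{sec:vector}
Fix $\chi_0\in\cF$. We recall the theorem of Tunnell and Saito (see \cite[Theorem 1.3]{YZZ}). For each place $v$ there is exactly one quaternion algebra $B_v\supset K_v$ such that $\pi_v$ has a Jacquet--Langlands transfer $\pi_v^B$ with $\operatorname{Hom}_{T_v}(\pi_v^B\otimes\chi_{0,v},\mathbb C)\neq0$. The root number is $+1$ if and only if an even number of the $B_v$ are division algebras.

The algebra $B_v$ is split if $v$ is good or splits in $K$. It is a division algebra if $v\mid\infty$, because a discrete series has no vector of weight zero. At the remaining places we have $v\in S$ and $T_v=T_v^c$, so $\chi_{0,v}$ depends only on $\cF$. Thus the root number is constant on $\cF$.

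Suppose from now on that $\varepsilon(\cF)=1$. The $B_v$ then come from a totally definite quaternion algebra $B\supset K$ over $F$. It is split at the good places, so there are finitely many possibilities for it. Let $G=B^\times/F^\times$, viewed as an algebraic group, and let $\pi^B$ be the transfer of $\pi$ to $G$. Fix a maximal order of $B$, and identify its completion with $M_2(\cO_{F,v})$ at each finite place where $B$ is split.

For $v\in S$ or $v\mid\infty$, the space $\pi_v^B$ contains a unit vector on which $T_v^c$ acts by $\chi_{0,v}^{-1}$. If $T_v$ is compact, this follows from the choice of $B_v$. If $v$ splits, we embed $T_v$ diagonally and take the appropriate character of $\cO_{F,v}^\times$, extended by zero, in the Kirillov model. Up to isomorphism there are finitely many possibilities for the pair $(K_v,\chi_0|_{T_v^c})$. For each of them we fix, once and for all, an embedding into $B_v$ (the diagonal one in the split case) and such a vector $\phi_v$. At good places we let $\phi_v$ be spherical.

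The resulting form $\phi=\otimes_v\phi_v\in\pi^B$, normalized in $L^2([G])$, belongs to a finite set which does not depend on $K$. Since $[G]$ is compact, $\phi\ll1$. Fix a compact open subgroup $\cK=\prod_{v<\infty}\cK_v$ which fixes $\phi$, depends only on $\phi$, comes from units of the maximal order, and has $\cK_v=\mathrm{PGL}_2(\cO_{F,v})$ at good places.

By the Skolem--Noether theorem and the local conjugacy of maximal orders, there is $g\in G(\A_F)$ with the following properties. For $v\in S$ or $v\mid\infty$, the map $t\mapsto g_v^{-1}tg_v$ is the embedding fixed above. For good $v$, we have $g_v^{-1}\cO_{K,v}g_v\subset M_2(\cO_{F,v})$. In particular, if a good $v$ splits, then $g_v^{-1}T_vg_v$ is conjugate to the diagonal torus under $\cK_v$.

For a function $\psi$ on $[G]$ and a character $\chi$ of $\mathcal C$, put
\[
\Pi_\chi(\psi)=\int_{[T]}\psi(tg)\chi(t)\,dt,\qquad\text{and set}\qquad w(\chi)=|\cF|\,|\Pi_\chi(\phi)|^2.
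\]
The function $t\mapsto\phi(tg)$ factors through $\mathcal C$, and $\Pi_\chi(\phi)=0$ unless $\chi\in\cF$.

\subsection{Waldspurger's formula}
Give $T_v$ the Haar measure for which the image of $\cO_{\mathfrak c,v}^\times$ has volume one if $v$ is finite, and $T_v$ has volume one if $v\mid\infty$. Let $V$ be the volume of $[T]$ for the product of these measures. It equals $|\mathcal C|$ divided by the order of a finite subgroup of $K^\times/F^\times$. Such a subgroup embeds in the roots of unity of $K$ by $t\mapsto t/\bar t$, so its order is bounded. By the class number formula and Siegel's theorem,
\begin{equation}\label{eq:volume}
V\gg|\mathcal C|\ge|\cF|,\qquad V\,L(1,\eta)\gg_\varepsilon D^{1/2-\varepsilon}.
\end{equation}

Let $\sigma$ be an infinite-dimensional automorphic representation of $G$. We use the same letter for its transfer to $\mathrm{PGL}_2$, which is a holomorphic form of even weights and hence tempered \cite{Bla}. Let $\psi=\otimes_v\psi_v\in\sigma$ have norm one, with each $\psi_v$ a unit vector. Define $\kappa_v(\sigma)$ as in \eqref{eq:kappa} for every finite $v$, and put
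\[
I_v=\int_{T_v}\langle\sigma(g_v^{-1}tg_v)\psi_v,\psi_v\rangle\,\chi_v(t)\,dt.
\]
In our normalization, Waldspurger's formula (\cite{Wal}; see \cite[Theorem 1.4]{YZZ}) reads
\begin{equation}\label{eq:wald}
|\Pi_\chi(\psi)|^2=\frac{C_F\,L(\frac12,\sigma\times\chi)}{V\,L(1,\eta)\,L(1,\sigma,\ad)}
\prod_{v\mid\infty}I_v\prod_{v<\infty}\frac{I_v}{\kappa_v(\sigma)L_v(\frac12,\sigma\times\chi)},
\end{equation}
where $C_F>0$ depends only on $F$. The number of places ramified in $K$ is unbounded, so we need the exact value of $I_v$ at all good places.

\begin{lemma}\label{lem:local}
If $v$ is good and $\psi_v$ is spherical, then $I_v=\kappa_v(\sigma)L_v(\frac12,\sigma\times\chi)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Hecke eigenvalue of $\sigma_v$, and write $q=q_v$, $X=X_v$, $\mu=\lambda/\sqrt q$ and $\beta=1/q$. Then
\[
\kappa_v(\sigma)=\frac{1-\eta_v\beta}{1+\beta}\big((1+\beta)^2-\mu^2\big).
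\]
Let $\varphi(k)$ be the matrix coefficient of $\psi_v$ at $\operatorname{diag}(\varpi_v^k,1)$, where $\varpi_v$ is a uniformizer. The Hecke relations are $(q+1)\varphi(1)=\lambda\sqrt q$ and $q\varphi(k+1)+\varphi(k-1)=\lambda\sqrt q\,\varphi(k)$ for $k\ge1$. They give
\[
\sum_{k\ge0}\varphi(k)X^k=\frac{1-\mu\beta X/(1+\beta)}{1-\mu X+\beta X^2}.
\]

If $v$ splits, we take twice the real part and subtract $1$ to find
\[
I_v=\sum_{k\in\mathbb Z}\varphi(|k|)X^k
=\frac{1-\beta}{1+\beta}\cdot\frac{(1+\beta)^2-\mu^2}{|1-\mu X+\beta X^2|^2}.
\]
If $v$ ramifies, the image of $\cO_{K,v}^\times$ has index two in $T_v$. A uniformizer of $K_v$ becomes an integral matrix whose determinant has valuation one. Hence
\[
I_v=1+\varphi(1)X=\frac1{1+\beta}\cdot\frac{(1+\beta)^2-\mu^2}{1-\mu X+\beta}.
\]
If $v$ is inert, then $I_v=1$ and $L_v(\frac12,\sigma\times\chi)^{-1}=(1+\beta)^2-\mu^2$. In each case we have the stated identity.
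\end{proof}

Let $\varphi_v$ denote the function $\varphi$ above for $\sigma=\pi^B$. The proof shows that $\rho_v=1$ for inert $v$, and that otherwise the Fourier coefficients of $\rho_v$ are the numbers $\varphi_v(|k|)$. Hence, if $\bk$ is supported on $q_v\le x$,
\begin{equation}\label{eq:fourier}
\E\Big(X^{\bk}\prod_{\substack{v\text{ good}\\ q_v\le x}}\rho_v\Big)=\prod_v\varphi_v(|k_v|).
\end{equation}

Given $\bk$, let $s\in T(\A_F)$ be the product of the $k_v$-th powers of uniformizers at the primes $\mathfrak P_v$, so that $\chi(s)=X^{\bk}$. Put $\tau=g^{-1}sg$ and $\cK(\bk)=\cK\cap\tau\cK\tau^{-1}$. If $k_v\neq0$, then $\tau_v$ lies in the double coset of $\operatorname{diag}(\varpi_v^{|k_v|},1)$. The group $\cK(\bk)_v$ is then conjugate to the Hecke congruence subgroup of level $\varpi_v^{|k_v|}$, and has index at most $2q_v^{|k_v|}$ in $\cK_v$. At all other places $\cK(\bk)_v=\cK_v$.

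\begin{lemma}\label{lem:period}
If $\psi$ is as in \eqref{eq:wald} and is fixed by $\cK(\bk)$, then
\[
|\Pi_\chi(\psi)|^2\ll N(\bk)^{O(1)}\frac{|L(\frac12,\sigma\times\chi)|}{V\,L(1,\eta)\,L(1,\sigma,\ad)}.
\]
\end{lemma}

\begin{proof}
We have $|I_v|\le1$ for $v\mid\infty$. By Lemma \ref{lem:local}, it remains to consider the places with $v\in S$ or $k_v\ne0$. At these places the reciprocal of $\kappa_v(\sigma)L_v(\frac12,\sigma\times\chi)$ is $O(1)$, since $\sigma_v$ is tempered.

If $v$ does not split, then $|I_v|\le\operatorname{vol}(T_v)\ll1$. If $v$ splits, we use the bound of Cowling, Haagerup and Howe \cite[Theorem 2]{CHH} for tempered representations. It shows that on the double coset of $\operatorname{diag}(\varpi_v^n,1)$, $n\ge0$, the matrix coefficient of $\psi_v$ has modulus at most
\[
[\mathrm{PGL}_2(\cO_{F,v}):\cK(\bk)_v]\,(n+1)q_v^{-n/2}.
\]
Summing over $n$ gives $I_v\ll1$ for $v\in S$, and $I_v\ll q_v^{|k_v|}$ when $k_v\neq0$. The product of these bounds, including the implied constants, is $\ll N(\bk)^{O(1)}$.
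\end{proof}

\subsection{Proof of Proposition \ref{prop:first}}
The bound \eqref{eq:wL} follows from \eqref{eq:volume} and Lemma \ref{lem:period} with $\psi=\phi$ and $\bk=0$.

By linearity it suffices to prove \eqref{eq:first} for $A=X^{\bk}$. Put $\Psi(z)=\phi(z)\overline{\phi(z\tau)}$. Since $\Pi_\chi(\phi)$ vanishes outside $\cF$, Parseval's identity on $\mathcal C$ gives
\[
\avg w(\chi)\chi(s)=\int_{[T]}\phi(tg)\overline{\phi(tsg)}\,dt=\Pi_1(\Psi).
\]
On the other hand $\int_{[G]}\Psi=\prod_v\varphi_v(|k_v|)$, which by \eqref{eq:fourier} is the main term in \eqref{eq:first}. It therefore remains to show that
\begin{equation}\label{eq:duke}
\Pi_1(\Psi)=\int_{[G]}\Psi+O\big(N(\bk)^{O(1)}D^{-\delta}\big).
\end{equation}

The function $\Psi$ is bounded and is fixed by $\cK(\bk)$. Its types under the compact group $G(F_\infty)$ belong to a fixed finite set. The space of $\cK(\bk)$-invariant functions with these types has dimension $\ll[\cK:\cK(\bk)]\le N(\bk)^2$. It has an orthonormal basis consisting of pure tensors $\psi$ in irreducible automorphic representations, and we expand $\Psi$ in this basis. The coefficients are $O(1)$, and the constant function gives the main term in \eqref{eq:duke}. So it suffices to prove that $\Pi_1(\psi)\ll N(\bk)^{O(1)}D^{-\delta}$ for the other basis elements.

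Suppose first that $\psi$ is a character. Then $\psi=\xi\circ\operatorname{Nrd}$ for a non-trivial quadratic Hecke character $\xi$, which is unramified at every good place. Since $\eta$ ramifies at some good place, $\xi\ne\eta$. By class field theory $\xi\circ N_{K/F}$ is non-trivial, and so $\Pi_1(\psi)=0$.

Otherwise $\psi$ lies in an infinite-dimensional representation $\sigma$, whose analytic conductor is $C(\sigma)\ll N(\bk)$. We have $L(s,\sigma\times1)=L(s,\sigma)L(s,\sigma\otimes\eta)$ and $C(\sigma\otimes\eta)\ll N(\bk)D^2$. By the theorem of Michel and Venkatesh \cite[Theorem 1.1]{MV2}, there is $\delta_0>0$ such that $L(\frac12,\sigma')\ll_FC(\sigma')^{1/4-\delta_0}$ for every unitary cuspidal representation $\sigma'$ of $\mathrm{GL}_2(\A_F)$. Also $L(1,\sigma,\ad)\gg C(\sigma)^{-O(1)}$ by \cite{Bru}. Lemma \ref{lem:period} and \eqref{eq:volume} now give
\[
|\Pi_1(\psi)|^2\ll N(\bk)^{O(1)}D^{-\delta_0}.
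\]
This proves \eqref{eq:duke} with $\delta=\delta_0/2$, and with it the proposition.\qed

\end{document}
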